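\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\Bb{{\mathbb B}}\def\Eb{{\mathbb E}}\def\Nb{{\mathbb N}}\def\Pb{{\mathbb P}}
\def\Qb{{\mathbb Q}}\def\Rb{{\mathbb R}}\def\Zb{{\mathbb Z}}
\def\F{{\mathcal F}}\def\G{{\mathcal G}}\def\Hc{{\mathcal H}}\def\Ps{{\mathsf P}}
\def\be{\beta}\def\de{\delta}\def\ep{\varepsilon}\def\om{\omega}\def\th{\theta}\def\ka{\kappa}

\title{Existence and monotonicity of the speed for excited random walks in all stationary environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider excited random walks on $\Zb^d$ whose random cookies push along the first coordinate. For every $d\ge2$ and every stationary cookie environment, we prove that the speed exists, that it is deterministic if the environment is ergodic, and that it is nondecreasing with respect to stochastic domination. The cookies may be infinite in number, unequal and of both signs. No ellipticity, mixing or exchangeability is assumed. Pham obtained these conclusions (with a possibly random limit) for $e_1$-exchangeable environments, in dimension $d\ge6$ for the existence, and for identical cookies in high dimension for the monotonicity. We also give two cases in which the monotonicity is strict. The proofs use cycle popping and an obstacle problem.
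\end{abstract}

\section{Introduction}

\subsection{Excited random walk with random cookies (ERWRC)}

The excited random walk goes back to Benjamini and Wilson \cite{BW03}, and its version with several cookies to Zerner \cite{Zer05}. This paper concerns the walk with $m$ random cookies ($m$-ERWRC) studied by Pham \cite{Pha15}.

Let $d\ge2$ and write sites as $y=(x,z)\in\Zb\times\Zb^{d-1}$. We call $\{x\}\times\Zb^{d-1}$ a \emph{column} and $\Zb\times\{z\}$ a \emph{line}. The steps $\pm e_1$ are horizontal and the other unit steps are vertical. An environment is a family $\be=(\be_k(y))_{k\ge1,\,y\in\Zb^d}$ of numbers in $[-1,1]$. The case of $m<\infty$ cookies is the case where $\be_k=0$ for $k>m$. The set $\Bb$ of environments is compact in the product topology, and $\th_y\be=\be(y+\cdot)$ denotes the shift. For $b\in[-1,1]$ and a unit step $e$, put
$$p_b(e)=\frac{1+b\,e\cdot e_1}{2d}.$$
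Under the quenched law $\Pb_{y,\be}$, the walk $Y_n=(X_n,Z_n)$ starts at $y$, and on its $k$-th visit to a site $w$ it chooses its step according to $p_{\be_k(w)}$. We write $\Pb_\be=\Pb_{0,\be}$. If $\be$ has law $\Qb$, the annealed law is $P=\Qb\otimes\Pb_\be$. Under $P$, the process $Z$ is a lazy simple random walk independent of $\be$.

Stationarity and ergodicity of $\Qb$ refer to the shifts $(\th_y)_{y\in\Zb^d}$. The law $\Qb$ is \emph{i.i.d.} if the stacks $(\be_k(y))_{k\ge1}$ are i.i.d.\ in $y$. It is \emph{$e_1$-exchangeable} if it is unchanged when the stacks are permuted separately within each line. We write $\Qb_1\prec\Qb_2$ if there is a \emph{monotone coupling}, that is, a pair $(\be,\be')$ with these marginals such that $\be\le\be'$ coordinatewise. Our main result is the following.

\begin{thm}\label{main}
Let $d\ge2$ and $1\le m\le\infty$.
\begin{itemize}
\item Law of large numbers: there is a Borel function $V:\Bb\to[-1,1]$ such that, for every stationary $\Qb$,
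$$\lim_{n\to\infty}\frac{X_n}{n}=V(\be)\qquad P\text{-a.s.}$$
Put $v(\Qb)=\Qb[V]$. If $\Qb$ is ergodic, then $V=v(\Qb)$ almost surely.
\item Monotonicity: if $\Qb_1\prec\Qb_2$ are stationary, then $v(\Qb_1)\le v(\Qb_2)$. In fact $V(\be)\le V(\be')$ almost surely under every monotone coupling.
\end{itemize}
\end{thm}

About the law of large numbers:

Theorem 1.1 of \cite{Pha15} gives convergence for $d\ge6$ when $\Qb$ is stationary and $e_1$-exchangeable, with a deterministic limit when $\Qb$ is i.i.d. Its proof uses the cut times of $Z$, following \cite{BSZ03,HoSu12}. The mean speed in \cite{Pha15} is our $v(\Qb)$, because conditioning on a cut time does not change the law of $\be$. For all $d\ge2$, renewal methods give laws of large numbers in i.i.d.\ environments under further assumptions \cite{BR07,MPRV12,KZ13}. A recent theorem of Holmes and Salisbury \cite{HS26} covers i.i.d.\ environments with infinitely many identical cookies. Stationary ergodic elliptic environments were treated in dimension one in \cite{Zer05,KZ13,ABO}.

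About the monotonicity of the speed:

In \cite{Pha15}, monotonicity is proved for exchangeable environments with identical cookies. It requires $d\ge d_0$ with $d_0$ not explicit, or $d\ge10$ and small cookies. By the lace expansion, van der Hofstad and Holmes \cite{vdHH10} treated one deterministic cookie for $d\ge9$. Holmes \cite{Hol12} treated the mean of an independent first cookie in an i.i.d.\ environment for $d\ge12$, and asked about stochastic domination in general. With infinitely many identical cookies the walk is a Markov chain and a direct coupling works \cite{HoSu12}. For dimension one, see \cite{Zer05,HS12,Pet}. Theorem \ref{main} removes the restrictions on the dimension, on the cookies and on the dependence between sites.

\subsection{Strict monotonicity}

The inequality in Theorem \ref{main} is not always strict. Take $\be_k(x,z)=b(x)$ for all $k$ and $z$, where the $b(x)$ are i.i.d., equal to $1/2$ with probability $p$ and to $-1/2$ otherwise. Then $X$ is a lazy one-dimensional random walk in random environment, and its speed vanishes for all $p\in[1/4,3/4]$ by \cite{Sol75}. The next theorem contains the strict inequalities of \cite{vdHH10,Hol12} mentioned above.

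\begin{thm}\label{strict}
Let $\Qb_1\prec\Qb_2$ and $\Qb_1\ne\Qb_2$. Then $v(\Qb_1)<v(\Qb_2)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $d\ge2$, both laws are i.i.d., and all cookies are nonnegative;
\item[(b)] $d\ge8$, and both laws are stationary and $e_1$-exchangeable.
\end{enumerate}
\end{thm}

In particular, with $m$ deterministic cookies of strength $b$, the speed is strictly increasing in $b\in[0,1]$ for all $m\ge1$ and $d\ge2$. Compare \cite[Theorem 1.2]{Pha15} and \cite{Pha15b}, where $m$ is large and $d\ge8$, respectively $d\ge4$. We do not settle strictness for general exchangeable laws when $d\le7$, nor for general ergodic laws with nonzero speed.

Two ideas drive the proofs.
\begin{itemize}
\item At an independent geometric time, the law of the excited walk is a mixture of the corresponding laws for Markov chains, and the mixing measure does not depend on the starting point. We obtain this from Wilson's cycle popping \cite{Wil96}. It gives monotonicity in the starting point. We then pass to monotonicity in the cookies, as Zerner \cite{Zer05} did in dimension one.
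\item Since $Z$ is a simple random walk, the walk cannot set many of its horizontal records at sites where the environment is atypical. We prove this by bounding the contact set of an obstacle problem. That device comes from stochastic homogenization \cite{CSW05}, and our $L^2$ bound resembles the duality estimate of \cite{PS97}.
\end{itemize}

Section \ref{S2} contains the proof of Theorem \ref{main}: the mixture formula, the comparison inequality, the existence of the speed, and its monotonicity, in this order. Theorem \ref{strict} is proved in Section \ref{S3}.

\section{Proof of Theorem \ref{main}}\label{S2}

Let $\be^{(n)}$ be the environment left after $n$ steps:
$$\be^{(n)}_k(w)=\be_{k+\ell}(w),\qquad \ell=\#\{j<n:Y_j=w\}.$$
It is determined by $\be$ and $Y_0,\dots,Y_{n-1}$. Given the first $n$ steps, the future of the walk has law $\Pb_{Y_n,\be^{(n)}}$.

For $q\in(0,1)$, let $\tau$ be independent of everything else, with $P(\tau\ge n)=q^n$. Put $\lambda=(1-q)/q$, so that $E\tau=1/\lambda$. We identify $b\in[-1,1]^{\Zb^d}$ with the \emph{static} environment $\be_k(y)=b(y)$, in which $Y$ is a Markov chain.

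\subsection{A construction of $m$-ERWRC by cycle popping}

\begin{lem}\label{mix}
For every $\be\in\Bb$ and $q\in(0,1)$ there is a probability measure $\pi$ on static environments such that
$$\Pb_{y,\be}(Y_\tau=w)=\int\Pb_{y,b}(Y_\tau=w)\,\pi(db)\qquad\text{for all }y,w\in\Zb^d.$$
\end{lem}

\begin{proof}
Fix a finite set $\Lambda\subset\Zb^d$, and let $\sigma$ be the minimum of $\tau$ and the exit time from $\Lambda$. Take independent instructions $I_k(w)$ for $k\ge1$ and $w\in\Lambda$. The instruction $I_k(w)$ is ``stop'' with probability $1-q$, and is the step $e$ with probability $qp_{\be_k(w)}(e)$. Consider a walker that obeys $I_k(w)$ on its $k$-th visit to $w$, and halts when it reads ``stop'' or leaves $\Lambda$. It halts at a site distributed as $Y_\sigma$.

If the top instructions of the stacks contain a directed cycle, we may \emph{pop} it, that is, delete those instructions. Almost surely each stack contains a stop, which is never deleted, so the number of pops is bounded. Two distinct cycles present at the same time are disjoint, so their pops commute. Hence the final state does not depend on the order of the pops. Let $N(w)$ be the number of instructions deleted at $w$, and let $F(w)=I_{N(w)+1}(w)$. The configuration $F$ has no cycle.

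For any $y$, we may begin by popping the loops of the walker from $y$, in the order in which it closes them. This leaves its loop-erased path on top of the stacks, and no later cycle can meet that path. Thus the walker from $y$ halts at the end of the $F$-path from $y$.

For $\mathbf n\in\Nb^\Lambda$, let $A_{\mathbf n}$ be the event that some sequence of pops deletes exactly $\mathbf n(w)$ instructions at each $w$. This event depends only on the $I_k(w)$ with $k\le\mathbf n(w)$. For every configuration $F_0$ without cycles,
$$\{N=\mathbf n,\ F=F_0\}=A_{\mathbf n}\cap\{I_{\mathbf n(w)+1}(w)=F_0(w)\text{ for all }w\in\Lambda\}.$$
So, given $N=\mathbf n$, the law of $F$ is that of independent instructions with drifts $b(w)=\be_{\mathbf n(w)+1}(w)$, conditioned to have no cycle. Applied to the static environment $b$, the same statement shows that this is the unconditional law of $F$ in $b$.

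This proves the formula with $\sigma$ in place of $\tau$. The mixing measure $\pi_\Lambda$ is the law of $(\be_{N(w)+1}(w))_{w\in\Lambda}$, extended by $0$ outside $\Lambda$, and it does not depend on $y$. In every environment, $Y_\sigma\ne Y_\tau$ has probability at most $q^{\operatorname{dist}(y,\Lambda^c)}$. Also, $b\mapsto\Pb_{y,b}(Y_\tau=w)$ is continuous. Any weak limit point of $\pi_\Lambda$ as $\Lambda\uparrow\Zb^d$ is therefore a suitable $\pi$.
\end{proof}

\subsection{Comparison of two environments}

Let $f:\Zb^d\to\Rb$ be Lipschitz and nondecreasing in the first coordinate. Set
$$u(y,\be)=\Eb_{y,\be}f(Y_\tau),\qquad g(y,\be)=u(y+e_1,\be)-u(y,\be).$$

\begin{lem}\label{grad}
For all $y$ and $\be$ we have $g(y,\be)\ge0$. If $q\ge1/2$, then also $g(y+e,\be)\le5d\,g(y,\be)$ for every vertical step $e$.
\end{lem}

\begin{proof}
By Lemma \ref{mix} we may assume that the environment is static. Then $Y_\tau$ is distributed as the position of the rate one continuous-time chain at an independent exponential time of rate $\lambda$. Run two such chains from $y$ and $y+e_1$, with the same vertical jumps and the same exponential time. Let their horizontal jumps be independent until they meet, and equal afterwards. The chains stay on a common line and never cross, so $g\ge0$.

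The initial total rate of events is $1+1/d+\lambda$, which is at most $5/2$ when $q\ge1/2$. The first event is then the vertical jump $e$ with probability at least $1/(5d)$. The Markov property gives the second claim.
\end{proof}

\begin{lem}\label{pert}
Let $\be,\be'\in\Bb$, and put $D_n=\be'^{(n)}_1(Y_n)-\be^{(n)}_1(Y_n)$. Then
$$u(y,\be')-u(y,\be)=\frac1{2d}\sum_{n\ge0}q^{n+1}\,\Eb_{y,\be'}\Big[D_n\big(g(Y_n,\be^{(n+1)})+g(Y_n-e_1,\be^{(n+1)})\big)\Big].$$
\end{lem}

\begin{proof}
Along any path, decomposing according to the first step gives
$$u(Y_n,\be^{(n)})=(1-q)f(Y_n)+q\sum_e p_{\be_1^{(n)}(Y_n)}(e)\,u(Y_n+e,\be^{(n+1)}).$$
Under $\Pb_{y,\be'}$ the next step has law $p_{\be'^{(n)}_1(Y_n)}$. Hence the conditional mean, given $Y_0,\dots,Y_n$, of
$$q\,u(Y_{n+1},\be^{(n+1)})-u(Y_n,\be^{(n)})+(1-q)f(Y_n)$$
equals $\frac{q}{2d}D_n\big(u(Y_n+e_1,\be^{(n+1)})-u(Y_n-e_1,\be^{(n+1)})\big)$. Multiply by $q^n$, take expectations and sum over $n$. The sum telescopes, because $u$ grows at most linearly, uniformly in the environment.
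\end{proof}

The last two lemmas give a comparison that holds in arbitrary deterministic environments.

\begin{cor}\label{comp}
If $\be\le\be'$, then $\Eb_{y,\be}f(Y_\tau)\le\Eb_{y,\be'}f(Y_\tau)$ for all $y$ and $q$.
\end{cor}

We shall let $q\to1$ by means of Abel's theorem. If $c_n/n\to c$, then
\begin{equation}\label{abel}
(1-q)E[c_\tau]=(1-q)^2\sum_{n\ge0}q^nc_n\longrightarrow c.
\end{equation}

\subsection{Existence of the speed}

Throughout this subsection, $\Qb$ is stationary and ergodic. Put $\F_n=\sigma(\be,Y_0,\dots,Y_n)$ and $M_n=\max_{j\le n}X_j$. We call $n$ a \emph{record time} if $X_n>X_j$ for all $j<n$. There are $M_n+1$ record times in $[0,n]$.

The vertical shifts act ergodically on the $\th_{e_1}$-invariant events, and $Z$ is independent of $\be$. Kakutani's random ergodic theorem \cite{Kak51} therefore shows that, for bounded $h$ with $h\circ\th_{e_1}=h$,
\begin{equation}\label{kak}
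\frac1n\sum_{j<n}h(\th_{Y_j}\be)=\frac1n\sum_{j<n}h(\th_{(0,Z_j)}\be)\longrightarrow\Qb[h]\qquad P\text{-a.s.}
\end{equation}

\subsubsection{Records in atypical environments}

\begin{lem}\label{rare}
Let $A\subset\Bb$ be Borel, and let $R_n$ be the number of record times $j\in[1,n]$ with $\th_{Y_j}\be\in A$. Then $\limsup_nR_n/n\le\sqrt{\Qb(A)}$, $P$-a.s.
\end{lem}

\begin{proof}
Fix $\de>\sqrt{\Qb(A)}$ and put $a(y)=1_A(\th_{y+e_1}\be)$. We write
$$\nabla\phi(y)=\phi(y+e_1)-\phi(y),\qquad\Delta\phi(y)=\frac12\sum_{e\perp e_1}\big(\phi(y+e)-\phi(y)\big).$$

\emph{Step 1: an obstacle problem.} For $\ep>0$, consider the equation
$$(d+\ep)\phi(y)=\Big[\frac12\sum_{e\perp e_1}\phi(y+e)+\max\{\phi(y),\,a(y)+\phi(y+e_1)\}-\de\Big]^+.$$
The right side is monotone in $\phi$ and $d$-Lipschitz in the supremum norm. Iteration from $0$ gives a solution $\phi=\phi_\ep\ge0$. It is a bounded function of $\th_y\be$, and it increases as $\ep$ decreases. The equation says that
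\begin{equation}\label{obst}
\psi:=\de+\ep\phi-\Delta\phi\ \ge\ (a+\nabla\phi)^+,\quad\text{with equality where }\phi>0.
\end{equation}
In the following expectations, all fields are evaluated at the origin.

On stationary fields, the bilinear form $\Qb[(\ep\phi_1-\Delta\phi_1)\phi_2]$ is symmetric, nonnegative and invariant under the shift by $e_1$. By Cauchy--Schwarz, $\Qb[(\ep\phi-\Delta\phi)\nabla\phi]\le0$. Since $\Qb[\nabla\phi]=0$, we get $\Qb[\psi\nabla\phi]\le0$. Where $\phi=0$, both $\psi$ and $\nabla\phi$ are nonnegative. Where $\phi>0$, \eqref{obst} gives $\psi\nabla\phi=\psi(\psi-a)$. Therefore $\Qb[\psi^2;\phi>0]\le\Qb[\psi a;\phi>0]$, and Cauchy--Schwarz yields
$$\Qb[\psi^2;\phi>0]\le\Qb(A).$$
On the other hand, $\Qb[\Delta\phi]=0$, and $\Delta\phi\ge0$ where $\phi=0$. Hence
$$\Qb[\psi;\phi>0]\ge\de\,\Qb(\phi>0).$$
These two bounds imply $\Qb(\phi>0)\le\Qb(A)/\de^2<1$, uniformly in $\ep$. The stationary set
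$$\Gamma=\{y:\phi_\ep(y)=0\text{ for all }\ep>0\}$$
thus contains the origin with positive probability.

Call an $(\F_j)$-adapted integer-valued process $\xi$ \emph{admissible} if $\xi_{j+1}-\xi_j\in\{0,1\}$, with $\xi_{j+1}=\xi_j$ whenever $Y_{j+1}-Y_j$ is vertical. Its \emph{gain} at step $j$ is $(\xi_{j+1}-\xi_j)a(\xi_j,Z_j)$. A step is horizontal with conditional probability $1/d$. So by \eqref{obst},
$$E\big[\phi(\xi_{j+1},Z_{j+1})+(\xi_{j+1}-\xi_j)a(\xi_j,Z_j)\,\big|\,\F_j\big]\le\Big(1+\frac\ep d\Big)\phi(\xi_j,Z_j)+\frac\de d.$$
Let $t$ be a stopping time with $(\xi_t,Z_t)\in\Gamma$, and let $L$ be $\F_t$-measurable. Multiply by $(1+\ep/d)^{-(j-t+1)}$, sum over $t\le j<t+L$, and let $\ep\to0$. This gives
\begin{equation}\label{gain}
E[\text{total gain in the $L$ steps following }t\mid\F_t]\le\de L/d.
\end{equation}

\emph{Step 2: the distance to $\Gamma$.} Extend $Z$ to a two-sided walk independent of $\be$. The set $\G=\{(x,n):(x,Z_n)\in\Gamma\}$ is a stationary random subset of $\Zb^2$. It is a.s.\ nonempty, by \eqref{kak} applied to the event that $\Gamma$ meets the line through the origin. Let $|\cdot|$ be the supremum norm on $\Zb^2$, let $r(p)$ be the distance from $p$ to $\G$, and put $r_k=\max_{|p|\le2^{k+1}}r(p)$. We claim that
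\begin{equation}\label{holes}
\sum_k(r_k/2^k)^3<\infty\qquad\text{a.s.}
\end{equation}
By stationarity,
$$E\sum_{p\ne0}\frac{r(p)}{|p|^3}1_{r(p)\le2|p|}=E\Big[r(0)\sum_{j\ge\max(1,r(0)/2)}\frac8{j^2}\Big]\le32.$$
Since $r(p)\le r(0)+|p|$, the indicator equals $1$ for all but finitely many $p$. So $\sum_{p\ne0}r(p)|p|^{-3}<\infty$ a.s. For large $k$ we have $r_k\le2^{k+2}$. As $r$ is $1$-Lipschitz, at least $r_k^2/4$ points with $|p|\le2^{k+1}$ then satisfy $r(p)\ge r_k/2$. Thus $r_k^3\le8\sum_{|p|\le2^{k+1}}r(p)$. Multiplying by $8^{-k}$ and summing over $k$ proves \eqref{holes}.

\emph{Step 3: cutting the trajectory into blocks.} Fix an integer $K\ge1$ and put $t_0=0$. Given $t_i$, let $s_i$ be the least $s\ge0$ such that
$$(x,t_i+s)\in\G\quad\text{for some }x\in[M_{t_i}+s,\,M_{t_i}+2s].$$
Let $x_i$ be the least such $x$, and put $L_i=K(s_i+1)$ and $t_{i+1}=t_i+s_i+L_i$. Both $t_i$ and $t_i+s_i$ are stopping times. If $t_i\le2^k$ and $7r_k\le2^k$, then $\G$ has a point within distance $r_k$ of $(M_{t_i}+7r_k,\,t_i+5r_k)$, which shows that $s_i\le6r_k$. So by \eqref{holes}, all the $s_i$ are finite, and for large $k$,
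\begin{equation}\label{blocks}
\max_{i:\,t_i\le2^k}L_i\le K(6r_k+1)=o(2^k),\qquad\sum_{i:\,t_i\le2^k}L_i\le2^k(1+o(1)).
\end{equation}

From time $t_i+s_i$ on, the process $\xi_j=\max(M_j,x_i)$ is admissible, and it starts at $x_i$. Let $G_i\in[0,L_i]$ be its gain up to time $t_{i+1}$, and put $\zeta_i=G_i-E[G_i\mid\F_{t_i+s_i}]$. At most $2s_i$ records in $(t_i,t_{i+1}]$ occur in columns $x\le x_i$. Every other record of this interval that is counted by $R$ contributes to $G_i$. By \eqref{gain},
\begin{equation}\label{incr}
R_{t_{i+1}}-R_{t_i}\le2s_i+G_i\le(2/K+\de/d)L_i+\zeta_i.
\end{equation}

It remains to control the martingale differences $\zeta_i$, which satisfy $|\zeta_i|\le L_i$. Put
$$\Sigma_j=\sum_k\Big(4^{-k}\sum_{i\le j}L_i^2\,1_{t_i\le2^k}\Big)^3.$$
By \eqref{holes} and \eqref{blocks}, $\sup_j\Sigma_j<\infty$ a.s. For a constant $C$, let $J$ be the first $j$ with $\Sigma_j>C$. The event $\{i<J\}$ belongs to $\F_{t_i+s_i}$. Burkholder's inequality therefore gives, with a universal constant $c$,
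$$E\sum_k\Big(2^{-k}\sum_{i<J}\zeta_i1_{t_i\le2^k}\Big)^6\le c\,E\sum_k\Big(4^{-k}\sum_{i<J}L_i^21_{t_i\le2^k}\Big)^3\le cC.$$
Almost surely $J=\infty$ for some integer $C$. Hence $\sum_{i:\,t_i\le2^k}\zeta_i=o(2^k)$ a.s.

Summing \eqref{incr} now gives $\limsup_k2^{-k}R_{2^k}\le2/K+\de/d$. Since $R_n$ is nondecreasing and $d\ge2$, we get $\limsup_nR_n/n\le4/K+\de$. Let $K\to\infty$ and $\de\downarrow\sqrt{\Qb(A)}$.
\end{proof}

\subsubsection{Almost sure convergence}

\begin{lem}\label{conv}
The sequence $X_n/n$ converges $P$-a.s.
\end{lem}

\begin{proof}
Let $B$ be the event that $X_n/n$ converges to a positive limit. It is enough to show that $M_n/n\to0$ a.s.\ on $B^c$. Indeed, the reflected environment $-\be_k(-x,z)$ is also stationary and ergodic. So the same statement for $-X$ shows that $X_n/n\to0$ unless $X_n/n$ has a nonzero limit.

Put $\rho_0=0$ and $\rho_{n+1}=\max(\rho_n,1)-(X_{n+1}-X_n)$. Then $\rho_n=0$ exactly when $n$ is a record time. The process $\Xi_n=(\th_{Y_n}\be^{(n)},\rho_n)$ is a Feller Markov chain on the compact metrizable space $\Bb\times\{0,1,\dots,\infty\}$. Let $\nu_n=\frac1n\sum_{j<n}\de_{\Xi_j}$. Almost surely, every weak limit point of $(\nu_n)$ is invariant for the chain. This follows from the strong law for martingales with bounded increments, applied to a countable dense set of continuous functions.

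Put $H(\om)=\Pb_\om(B)$. Every invariant probability measure $\nu$ satisfies
\begin{equation}\label{inv}
\nu\{(\om,0):H(\om)<1\}=0.
\end{equation}
To see this, start the chain from $\nu$. The sequence $(\Xi_n,Y_{n+1}-Y_n)$ is then stationary, so $X_n/n$ converges by Birkhoff's theorem. By the same theorem, a.s.\ on $\{\rho_0=0\}$ the times with $\rho_n=0$ have positive density. On that event they are the record times, so $\lim M_n/n>0$ and $B$ occurs.

We now transfer \eqref{inv} to the actual walk. Decomposing $B$ at the last visit to the columns $x\le0$ gives
$$H(\om)=\sum_\gamma\Pb_\om(Y\text{ begins with }\gamma)\,h_\gamma(\om).$$
Here $\gamma$ runs over the finite paths from $0$ whose last step goes from column $0$ to column $1$. The factor $h_\gamma(\om)$ is the probability that the walk, continued after $\gamma$, stays in the columns $x\ge1$ and satisfies $B$. The first factor is continuous in $\om$. The second is Borel and depends only on the cookies in the columns $x\ge1$.

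Fix $i\ge1$. By Lusin's theorem there is a closed set $K_i\subset\Bb$, depending only on the columns $x\ge1$, such that $\Qb(K_i^c)\le i^{-2}$ and all the $h_\gamma$ are continuous on $K_i$. Then $H$ is lower semicontinuous on $K_i$, so the set
$$C_i=\{(\om,0):\om\in K_i,\ H(\om)\le1/2\}$$
is closed. By \eqref{inv} and the portmanteau theorem, $\nu_n(C_i)\to0$ a.s.

At a record time $n$, the environments $\th_{Y_n}\be^{(n)}$ and $\th_{Y_n}\be$ agree in the columns $x\ge1$. Lemma \ref{rare} therefore gives $\limsup_n\nu_n(K_i^c\times\{0\})\le1/i$ a.s. Finally, $H(\th_{Y_n}\be^{(n)})=P(B\mid\F_n)$ tends to $0$ a.s.\ on $B^c$, by L\'evy's zero--one law. Combining these three facts,
$$\limsup_n\frac{M_n}n=\limsup_n\nu_n(\Bb\times\{0\})\le\frac1i\qquad\text{a.s.\ on }B^c.$$
Let $i\to\infty$.
\end{proof}

\subsubsection{The limit is deterministic}

Write $W=\limsup_nX_n/n$.

\begin{lem}\label{const}
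The random variable $W$ is $P$-a.s.\ constant.
\end{lem}

\begin{proof}
By reflection, it suffices to treat $W^+$. Put $h(\be)=\Eb_\be W^+$ and
$$\bar h(\be)=\limsup_{N\to\infty}\frac1N\sum_{L=1}^Nh(\th_{-Le_1}\be).$$
The function $\bar h$ is $\th_{e_1}$-invariant. By Birkhoff's theorem it is a.s.\ a limit, and $\Qb[\bar h]=EW^+$.

For $y\in\Zb^d$ and a finite set $S$, put $\eta_L(y,S)=\Pb_{y-Le_1,\be}(W>0,\ Y\text{ visits }S)$. By stationarity,
$$\Qb\Big[\frac1N\sum_{L=1}^N\eta_L(y,S)\Big]\le\sum_{w\in S}E\Big[\frac{1_{W>0}}N\,\#\{1\le L\le N:Y\text{ visits }w-y+Le_1\}\Big].$$
On $\{W>0\}$, Lemma \ref{conv} shows that the sites in question can be visited only during the first $O(N)$ steps. They lie on one line, where the walk spends $o(N)$ of these steps. So the right side tends to $0$ by bounded convergence. Consequently, for a.e.\ $\be$,
\begin{equation}\label{avoid}
\liminf_{N\to\infty}\frac1N\sum_{L=1}^N\eta_L(y,S)=0\qquad\text{for all $y$ and all finite $S$}.
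\end{equation}
Also, for a.e.\ $\be$, the sequence $X_n/n$ converges a.s.\ from every starting point.

Fix such a $\be$ and an initial path $Y_0,\dots,Y_n$ of positive probability. Take $y=Y_n$ and $S=\{Y_0,\dots,Y_{n-1}\}$, and keep $\om=\be^{(n)}$ fixed. Then $\om=\be$ outside $S$. Lemma \ref{grad} with $f(x,z)=x^+$ gives
$$\Eb_{y,\om}X_\tau^+\ \ge\ \Eb_{y-Le_1,\om}X_\tau^+\ \ge\ \Eb_{y-Le_1,\be}\big[X_\tau^+;\ Y\text{ never visits }S\big].$$
Multiply by $1-q$ and let $q\to1$. By \eqref{abel} and bounded convergence,
$$\Eb_{y,\om}W^+\ge h(\th_{y-Le_1}\be)-\eta_L(y,S).$$
Averaging over $L$ and using \eqref{avoid}, we obtain
$$E[W^+\mid\F_n]\ge\bar h(\th_{Y_n}\be)\qquad\text{a.s.}$$
The left side converges to $W^+$. By \eqref{kak}, the Ces\`aro means of the right side converge to $EW^+$. Hence $W^+\ge EW^+$ a.s., which forces equality.
\end{proof}

Define $V(\be)=\Eb_\be W$. By Lemmas \ref{conv} and \ref{const}, the Borel set
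$$\Bb_0=\{\be:\Pb_\be(X_n/n\to V(\be))=1\}$$
has full measure under every ergodic law, and $V$ is a.s.\ constant under such a law. By the ergodic decomposition, $\Bb_0$ has full measure under every stationary law. This proves the law of large numbers.

\subsection{Monotonicity of the speed}

For $\be\in\Bb_0$, \eqref{abel} and bounded convergence give
\begin{equation}\label{Vabel}
V(\be)=\lim_{q\to1}(1-q)\Eb_\be X_\tau.
\end{equation}
Corollary \ref{comp} with $f(x,z)=x$ then shows that $V$ is nondecreasing on $\Bb_0$. Under a monotone coupling of two stationary laws, both environments belong to $\Bb_0$ a.s. This completes the proof of Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{strict}}\label{S3}

\subsection{The derivative along an interpolation}

We first choose a monotone coupling $(\be,\be')$. In case (a), we take the pairs of stacks to be i.i.d. In case (b), we take the pair to be jointly stationary and $e_1$-exchangeable, which is possible for the following reason. The monotone couplings form a nonempty compact convex set. This set is preserved by the shifts and by the finitely supported permutations within lines. These maps generate an amenable group, so they have a common fixed point. Any permutation within lines agrees on a given finite set with a finitely supported one, so the fixed point is exchangeable.

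Since $\Qb_1\ne\Qb_2$, we can fix $k$ with $\alpha=E[\be'_k(0)-\be_k(0)]>0$. As in \cite{Pha15}, we interpolate by $\om_t=(1-t)\be+t\be'$. From now on $f(x,z)=x$ and $q\ge1/2$, so that $0\le g\le1+2/\lambda$.

Put $\Phi_q(t)=E\,u(0,\om_t)$. Apply Lemma \ref{pert} to $\om_t$ and $\om_s$, divide by $s-t$, and let $s\to t$. The law of the first $n$ steps is continuous in $s$. Hence $\Phi_q$ is Lipschitz and differentiable, and
$$\Phi_q'(t)\ge\frac1{2d}\sum_{n\ge0}q^{n+1}E\big[D_n\,g(Y_n,\om^{(n+1)})\big]\ge0.$$
Here the walk moves in $\om=\om_t$, and $D_n=\be'^{(n)}_1(Y_n)-\be_1^{(n)}(Y_n)\in[0,2]$. By \eqref{Vabel} and Fatou's lemma, it suffices to prove for each fixed $t\in(0,1)$ that
\begin{equation}\label{goal}
\liminf_{q\to1}\ (1-q)\sum_{n\ge0}q^nE\big[D_n\,g(Y_n,\om^{(n+1)})\big]>0.
\end{equation}
Let $\Ps=I+\Delta/d$ be the transition operator of $Z$, acting on the vertical coordinate. Lemma \ref{grad} gives
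\begin{equation}\label{harn}
\Ps^Lg\le(5d)^Lg\qquad(L\ge0).
\end{equation}
A \emph{round trip} will mean the two steps $e_2,-e_2$.

\subsection{Nonnegative i.i.d.\ cookies}

In case (a), the environment $\om$ is i.i.d.\ and nonnegative, and $E\om_k(0)>0$. Let $v$ be its speed. The next lemma adapts the renewal argument of \cite{BR07}.

\begin{lem}\label{renew}
We have $v>0$, and there is a constant $C$ such that for all $n$,
$$EX_n\ge vn-C,\qquad EM_n\le vn+C.$$
The second bound remains true, with the same $C$, if the walk starts anywhere in the columns $x\le0$ and the cookies in those columns are replaced by arbitrary fixed nonnegative ones.
\end{lem}

\begin{proof}
Use the coupling of \cite{BW03} with a simple random walk $S$ on $\Zb^d$. The walk $Y$ copies the steps of $S$, except that a step $-e_1$ is reversed with probability equal to the current cookie. Each reversal increases $X_n-S_n\cdot e_1$ by $2$. In particular $\sup_nX_n=\infty$ a.s., whatever the nonnegative cookies are.

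Call $n$ a \emph{tan time} if $S_n\cdot e_1>S_j\cdot e_1$ for all $j<n$ with $S_j\cdot e_2=S_n\cdot e_2$. At a tan time, $Y$ is at a new site. By \cite[Section 4.1]{BR07}, there is $c>0$ such that, for large $n$, there are at least $n^{7/10}$ tan times up to time $n$, except with probability at most $e^{-n^c}$.

Given the trajectories up to a tan time, the probability of making $k-1$ round trips followed by a reversal is $(2d)^{1-2k}E\om_k(0)>0$. Use tan times at least $2k$ apart, and apply Hoeffding's inequality to these trials and to $S_n\cdot e_1$. With new positive constants $C$ and $c$, we get
\begin{equation}\label{sup}
P(X_n<n^{3/5})\le Ce^{-n^c}.
\end{equation}
Suppose the first $\ell$ steps of $S$ all equal $e_1$. Then the tan times of $S_{\ell+\cdot}$ give tan times of $S$, so \eqref{sup} holds conditionally for $X_{\ell+n}-\ell$, uniformly in $\ell$. Taking $\ell$ large shows that $P(X_n\ge0\text{ for all }n)>0$.

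Let $\ka_1<\ka_2<\cdots$ be the record times in the columns $x\ge1$ after which the walk never goes to the left of its current column. We recall the usual construction \cite{SZ99,BR07}. On reaching column $1$, and at the first record after each failure, the walk begins an attempt never to go to the left of its current column. During an attempt it reads only stacks that were untouched when the attempt began. So the attempts, up to the first success, are independent translated copies of the original walk stopped on entering column $-1$.

It follows that the law of $X_{\ka_1}$ is not affected by the modifications allowed in the statement. It also follows that the increments $(\ka_{i+1}-\ka_i,X_{\ka_{i+1}}-X_{\ka_i})$ are i.i.d. Their law is that of $(\ka_1,X_{\ka_1})$ for the unmodified walk, conditioned on $\inf_nX_n\ge0$.

By \eqref{sup}, the duration of a failed attempt has all moments, hence so does $X_{\ka_1}$. For the unmodified walk,
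$$P(\ka_1>n)\le P(X_{\ka_1}>n^{3/5})+P(X_n<n^{3/5}),$$
so $\ka_1$ has all moments too. Thus $v=E[X_{\ka_2}-X_{\ka_1}]/E[\ka_2-\ka_1]>0$.

Let $I$ be the least $i$ with $\ka_i-\ka_1\ge n$. The mean overshoot of a renewal process with square integrable increments is bounded \cite{Lor70}, so $E[\ka_I-\ka_1]\le n+C$. Wald's identity gives $E[X_{\ka_I}-X_{\ka_1}]=vE[\ka_I-\ka_1]$. The two bounds now follow from $X_n\ge X_{\ka_I}-(\ka_I-n)$ and $M_n\le X_{\ka_I}$.
\end{proof}

Put $\chi(y,\cdot)=u(y,\cdot)-y\cdot e_1$. In a static environment $b$, the first-step equation reads
$$\lambda\chi(y)=(\Ps\chi-\chi)(y)+\frac{1+b(y)}{2d}g(y)-\frac{1-b(y)}{2d}g(y-e_1).$$
Since $g\ge0$ and $1+\lambda=1/q$, this implies $\chi\le q\Ps\chi+g$. The last inequality is linear and does not involve $b$. By Lemma \ref{mix} it therefore holds in every cookie environment. Iterating it and using \eqref{harn}, we obtain
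\begin{equation}\label{iter}
\chi\le q^L\Ps^L\chi+(5d)^Lg\qquad(L\ge1).
\end{equation}

Let $\Hc_n$ be generated by $Y_0,\dots,Y_n$ and by the pairs of stacks in the columns $x\le M_n$. Given $\Hc_n$, the remaining pairs are i.i.d.\ with their original law. Put $U=v/\lambda+C$. By Lemma \ref{renew},
\begin{equation}\label{upper}
E[u(y,\om^{(j)})\mid\Hc_n]\le M_n+U\qquad\text{for }y\cdot e_1\le M_n\text{ and }j\in\{n,n+1\}.
\end{equation}
Hence $\gamma_n=M_n+U-E[u(Y_n,\om^{(n)})\mid\Hc_n]$ is nonnegative. By Lemma \ref{renew} again,
$$E\gamma_n=EM_n+U-EX_{n+\tau}\le3C.$$

Put $\bar D_n=D_n1_{X_n=M_n}$, which is $\Hc_n$-measurable. The next step is $e_2$ with conditional probability $1/(2d)$, so
\begin{align*}
E\big[\bar D_n\,\chi(Y_n+e_2,\om^{(n+1)})\big]&=2d\,E\big[\bar D_n1_{Y_{n+1}=Y_n+e_2}(U-\gamma_{n+1})\big]\\
&\ge U\,E\bar D_n-12dC.
\end{align*}
By \eqref{iter}, \eqref{upper} and Lemma \ref{grad}, the same expectation is at most
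$$q^LU\,E\bar D_n+(5d)^{L+1}E\big[D_n\,g(Y_n,\om^{(n+1)})\big].$$
Therefore
$$(5d)^{L+1}E\big[D_n\,g(Y_n,\om^{(n+1)})\big]\ge(1-q^L)U\,E\bar D_n-12dC.$$
As $q\to1$, we have $(1-q^L)U\to Lv$. By considering $k-1$ round trips after a record time, we also get
$$E\bar D_{n+2k-2}\ge\alpha(2d)^{2-2k}P(n\text{ is a record time}).$$
The Ces\`aro means of these probabilities tend to $v$. So the left side of \eqref{goal} is at least
$$(5d)^{-L-1}\big(L\alpha(2d)^{2-2k}v^2-12dC\big),$$
which is positive for large $L$. This proves case (a).

\subsection{Exchangeable cookies in dimension $d\ge8$}

An integer $j$ is a cut time of the two-sided vertical walk if $Z_{(-\infty,j)}\cap Z_{[j,\infty)}=\emptyset$. For $d\ge8$, the first positive cut time $T$ is integrable; see \cite{BSZ03} and \cite[Section 2.1]{Pha15}.

Fix $n\ge2k-2$. Consider the event that $Z$ is at a new point at time $n-2k+2$ and then makes $k-1$ round trips. Since $Z$ is transient, the probability of this event is bounded below uniformly in $n$. On this event, the site at which the walk enters the new line is chosen without reading that line. By exchangeability, the conditional mean of $D_n$ on this event is $\alpha$. Hence $ED_n\ge c_0$ for some $c_0>0$ independent of $n$.

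Let $Z'$ be a two-sided vertical walk that agrees with $Z$ up to time $n$ and then continues independently. Let $n+T'$ be its first cut time after $n$, so that $T'$ has the law of $T$. Fix $L\ge1$. In the environment $\om^{(n+1)}$, run two walks from $(X_n,Z'_{n+L})$ and $(X_n+1,Z'_{n+L})$, both with vertical component $Z'_{n+L+\cdot}$. Given $(\be,\be')$ and $Y_0,\dots,Y_n$, their mean horizontal gap after $\tau$ steps is $\Ps^Lg(Y_n,\om^{(n+1)})$.

The gap starts at $1$ and changes by at most $2$ in each of the first $(T'-L)^+$ steps. The lines used after those steps have not been visited earlier by either of the two walks, nor by $Y_0,\dots,Y_n$. Condition on $Z'$, on the pair of environments outside those lines, and on the three initial trajectories. This determines $D_n$. By exchangeability, the conditional law of the environment on those lines is invariant under horizontal translation. So all later increments of the gap have conditional mean zero. Together with \eqref{harn}, this gives
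\begin{align*}
(5d)^LE\big[D_n\,g(Y_n,\om^{(n+1)})\big]&\ge E\big[D_n\,\Ps^Lg(Y_n,\om^{(n+1)})\big]\\
&\ge c_0-4E(T-L)^+.
\end{align*}
For large $L$ the right side is positive, and it depends on neither $n$ nor $q$. This proves \eqref{goal} in case (b), and completes the proof of Theorem \ref{strict}.\qed

\end{document}
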